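\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,booktabs,tabularx,array}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Theta values at almost all algebraic points]
{Algebraic independence of theta values and transcendence of certain
$q$-series at almost all algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Siegel--Shidlovskii theorem for Jacobi theta
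functions, valid at almost all algebraic points. If functions built from
theta functions with algebraic nomes are algebraically independent over
$\C(z)$, then their values at almost every integer are algebraically
independent over any given finitely generated field. For example,
$\sum_{n\in\Z}2^{-n(n-1)/2}a^n$ and $\sum_{n\in\Z}3^{-n(n-1)/2}a^n$ are
algebraically independent for a set of integers $a$ of density one.
We deduce that, in every algebraic base, the Tschakaloff series, the
$q$-exponential function and the series $\sum_{n\geq1}(q^n+z)^{-1}$ are
transcendental at at least half of all positive rational points and, in real
bases, at almost all rational points of the unit circle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $0<|r|<1$ and $q=r^{-1}$. We call $r$ a \emph{nome}. Much of the
arithmetic theory of $q$-series has grown around the three functions
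\[
T(z)=\sum_{n=0}^{\infty}r^{n(n+1)/2}z^n,\qquad
E(z)=\prod_{n=1}^{\infty}(1+r^nz),\qquad
L(z)=\sum_{n=1}^{\infty}\frac1{q^n+z}.
\]
For an integer $q$, their values at nonzero rational points, apart from the
zeros of $E$ and the poles of $L$, are irrational by theorems of Tschakaloff,
Lototsky and Borwein~\cite{Bor}. These values of $T$ and $E$ are not quadratic,
by work of B\'ezivin~\cite{Bez} and of
Krattenthaler--Rochev--V\"a\"an\"anen--Zudilin~\cite{KRVZ}.
There is also a general theory of linear independence~\cite{AMV}.
Recently Koizumi--Yokoi~\cite{KY} found Ap\'ery-type approximations for a
family of such series, and bounded the irrationality measure of Ramanujan's
$\psi(r)=T(1)$ by $18/7$. All these methods restrict the base $q$, and they
exclude only algebraic numbers of small degree.

The transcendence problem for such series goes back to Mahler~\cite{Mah};
see the introduction of~\cite{KRVZ}. To describe what is known, put
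$\partial=z\,d/dz$ and
\[
\theta(z)=\theta(z;r):=\sum_{n\in\Z}(-1)^nr^{n(n-1)/2}z^n
=(z;r)_\infty(r/z;r)_\infty(r;r)_\infty,
\qquad \zeta:=\frac{\partial\theta}{\theta},
\]
where $(u;r)_\infty=\prod_{j\geq0}(1-ur^j)$. Then
$\theta(rz)=-z^{-1}\theta(z)$, and
\begin{equation}\label{eq:reflection}
\begin{aligned}
\theta(-z)&=zT(z)+T(1/z)=(r;r)_\infty(1+z)E(z)E(1/z),\\
\zeta(-z)&=\frac z{1+z}+zL(z)-z^{-1}L(1/z).
\end{aligned}
\end{equation}
If $z$ is a torsion point of $\C^\times/r^{\Z}$, then $\theta(z)$ is
essentially the value of a modular form. For algebraic $r$, Nesterenko's
theorem~\cite{Nes} then applies, and it gives the transcendence of $\psi(r)$
\cite{Ber,DNNS}. At other algebraic points the transcendence of $\theta(z)$ is
open, even for integer $q$~\cite{Amo}. Nor does Nesterenko's theorem compare
multiplicatively independent nomes, such as $1/2$ and $1/3$.
We solve both problems for almost all algebraic $z$.

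\subsection{Sparse sets}

A set $S\subset\Qb^\times$ is \emph{$(D,R)$-sparse} if it contains no set
\[
aA_1\cdots A_D=\{aa_1\cdots a_D:a_j\in A_j\},
\]
where $a\in\Qb^\times$ and each $A_j$ consists of $R$ multiplicatively
independent algebraic numbers. It is \emph{sparse} if this holds for some
$D,R\geq1$. Lemma~\ref{lem:count} shows that a $(D,R)$-sparse set contains only
\begin{equation}\label{eq:count}
O_{D,R}\!\left(\frac{X(\log\log X)^D}{\log X}\right)
\end{equation}
of the positive integers up to $X$. Such a set also has density zero among the
positive rational numbers, and among the rational points of the unit circle,
ordered by height.

\subsection{Main algebraic independence results}

Let $\mathcal F$ be the field of meromorphic functions on $\C^\times$ generated
over $\C(z)$ by all the functions
\[
\partial^j\theta(cz;r)\qquad
(j\geq0,\quad c\in\C^\times,\quad r\in\Qb,\quad 0<|r|<1).
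\]

\begin{theorem}\label{thm:main}
Let $f_1,\ldots,f_m\in\mathcal F$ be algebraically independent over $\C(z)$,
and let $K\subset\C$ be a field of finite transcendence degree. For all
$\gamma\in\Qb^\times$ outside a $(D,R)$-sparse set, the numbers
$f_1(\gamma),\ldots,f_m(\gamma)$ are defined and algebraically independent
over $K$. Here $D$ and $R$ depend only on $f_1,\ldots,f_m$ and $\trdeg_\Q K$.
\end{theorem}

No bound is imposed on the degree or the height of the relations excluded.
Since $D$ and $R$ are uniform in $K$, the theorem can be iterated: for almost
all $l$-tuples of positive integers, the $lm$ values are algebraically
independent over $K$.

\begin{corollary}\label{cor:explicit}
Let $r_1,\ldots,r_s$ be pairwise multiplicatively independent algebraic nomes,
and let $K$ be as above. For all $\gamma\in\Qb^\times$ outside a sparse set,
the $3s$ numbers
\[
\sum_{n\in\Z}n^jr_i^{\,n(n-1)/2}\gamma^n\qquad(1\leq i\leq s,\quad j=0,1,2)
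\]
are algebraically independent over $K$.
\end{corollary}

The value $j=3$ cannot be added, because $\theta$ satisfies an algebraic
differential equation of order three.

\subsection{Transcendence results}

\begin{theorem}\label{thm:series}
Let $r$ be an algebraic nome, and let $f$ be one of $T,E,L$.
\begin{enumerate}
\item For all $\gamma\in\Qb^\times$ outside a sparse set, at least one of
$f(\gamma)$ and $f(1/\gamma)$ is transcendental. Hence the positive rational
numbers at which $f$ is transcendental have lower density at least $1/2$.
\item If $r$ is real, then $f(\gamma)$ is transcendental for all algebraic
$\gamma$ with $|\gamma|=1$ outside a sparse set, and hence at almost all
rational points of the unit circle.
\end{enumerate}
\end{theorem}

A finitely generated group is itself sparse. The next theorem treats such
groups by a separate argument.

\begin{theorem}\label{thm:finite}
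Let $r$ be an algebraic nome, $\kappa\in\C^\times$, and
$\Gamma\subset\Qb^\times$ a finitely generated group. The elements
$\gamma\in\Gamma$ for which $\kappa\theta(\gamma)$ or $\zeta(\gamma)$ is
algebraic lie in finitely many classes modulo $r^\Z$.

In particular, if $r$ is real and $\gamma$ is algebraic, of modulus one and
not a root of unity, then $T(\gamma^n)$, $E(\gamma^n)$ and $L(\gamma^n)$ are
transcendental for all but finitely many $n\in\Z$.
\end{theorem}

\subsection{Summary of results}

The second column refers to an integer base $q$ and rational points.
In the third, the bases are arbitrary algebraic numbers with $|q|>1$.

\begin{center}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}p{0.22\textwidth}
>{\raggedright\arraybackslash}p{0.29\textwidth}
>{\raggedright\arraybackslash}X@{}}
\toprule
Values & Previous results & This paper\\
\midrule
$\theta,\partial\theta,\partial^2\theta$ & Linear independence over $\Q$
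& Algebraically independent at almost all points, also across bases\\
$T,E$ & Not quadratic \cite{Bez,KRVZ}
& Transcendental at at least half of the positive rational points\\
$L$ & Irrational \cite{Bor} & As for $T$ and $E$\\
\bottomrule
\end{tabularx}
\end{center}

We do not determine the exceptional sets. Thus Mahler's problem remains open
at any prescribed non-torsion point. Our results also give nothing new at
torsion points, where the series of~\cite[Theorem~1.4]{KY} lie.

The proof of Theorem~\ref{thm:main} has one arithmetic step, carried out in
Section~\ref{sec:rank} with the tools of Section~\ref{sec:tools}. It shows that
the images of algebraic numbers in $\C^\times/r^\Z$ generate fields of large
transcendence degree. We follow the scheme of Philippon~\cite{Phi},
Waldschmidt~\cite{Wal} and Diaz~\cite{Dia}, and exploit the slow growth of
$\theta$ on $\C^\times$. In Section~\ref{sec:generic} we turn this lower bound
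for many points into the maximal transcendence degree at a typical point.
This uses invariant differentials in the manner of Ax~\cite{Ax}, and a
maximal-rank argument of the kind used by Flanders~\cite{Fla}.
Section~\ref{sec:theta} proves Theorems~\ref{thm:main} and~\ref{thm:series},
and Section~\ref{sec:finite} proves Theorem~\ref{thm:finite}.

\section{Tools for transcendence proofs}\label{sec:tools}

\subsection{Counting in sparse sets}

If $S$ is $(D,R)$-sparse, so is $aS$ for every $a\in\Qb^\times$.
If $S_0$ is finite, then $S\cup S_0$ is $(D+1,R+|S_0|R^D)$-sparse.
Indeed, given $aA_0A_1\cdots A_D$, shrink $A_1,\ldots,A_D$ to $R$ elements and
choose $a_0\in A_0$ so that $aa_0A_1\cdots A_D$ misses $S_0$.

\begin{lemma}\label{lem:count}
Let $S$ be $(D,R)$-sparse. The number of positive integers $n\leq X$ in $S$ is
bounded by \eqref{eq:count}. So is the number of Gaussian integers $w$ with
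$0<|w|^2\leq X$ and $w/\bar w\in S$.
\end{lemma}

\begin{proof}
By a theorem of Erd\H os~\cite{Erd}, there is $\eta=\eta(D,R)>0$ with the
following property. A subset of $I_1\times\cdots\times I_D$ which contains no
product of $R$-element subsets has density $O(m^{-\eta})$ when all $|I_j|=m$.
By averaging over subsets, this also holds when all $|I_j|\geq m$.

Let $y$ be a power of $2$ with $y\asymp(\log X)^{2/\eta}$. Divide the primes
larger than $y$ into dyadic blocks. For large $X$, each block has at least
$\sqrt y$ elements. For fixed $a$ and fixed blocks $I_1,\ldots,I_D$, the tuples
with $ap_1\cdots p_D\in S$ therefore have density $O(1/\log X)$. If one tuple
has $ap_1\cdots p_D\leq X$, then all have $ap_1\cdots p_D\leq2^DX$. Hence the
number of $n\leq X$ in $S$ with at least $D$ prime factors larger than $y$ is
\[
\ll\frac1{\log X}\sum_{p_1,\ldots,p_D\leq2X}\frac{X}{p_1\cdots p_D}
\ll\frac{X(\log\log X)^D}{\log X}.
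\]

Let $\nu(n)$ count the prime factors of $n$ larger than $y$, with multiplicity.
Put $\lambda=1/\log\log X$ and $f(n)=\lambda^{\nu(n)}$. A nonnegative
multiplicative function bounded by the divisor function satisfies
\cite[Chapter~III.3]{Ten}
\[
\sum_{n\leq X}f(n)\ll\frac X{\log X}\exp\Bigl(\sum_{p\leq X}\frac{f(p)}p\Bigr).
\]
Here the right side is $O(X\log y/\log X)$. Multiplying by $\lambda^{1-D}$, we
see that the number of $n\leq X$ with $\nu(n)<D$ is bounded by
\eqref{eq:count}.

For the second assertion, use the split Gaussian primes $\varpi$, grouped by
norm. Any $2R$ of them yield $R$ multiplicatively independent numbers
$\varpi/\bar\varpi$, so the first step is unchanged. In the second step, let
$\nu$ count only primes congruent to $1$ modulo $4$, and multiply $f(n)$ by the
number of ideals of norm $n$.
\end{proof}

Applying the lemma to $bS$ for each denominator $b$ gives density zero among
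the positive rational numbers. The rational points of the unit circle are the
numbers $w/\bar w$ with $w$ primitive. Their heights are comparable to $|w|^2$,
so we also obtain density zero there.

\subsection{A criterion for algebraic independence}

We use the following special case of Philippon's criterion
\cite[Th\'eor\`eme~2.11]{Phi}.

\begin{lemma}\label{lem:criterion}
Let $F\subset\C$ be a number field, $\xi\in\C^h$, and $t\geq0$ an integer.
Let $b\geq2$, $u>b+2t$ and $c,C>0$. Suppose that, for every large integer $M$,
there is a finite set of polynomials in $\mathcal O_F[X_1,\ldots,X_h]$ such that
\begin{enumerate}
\item their degrees are at most $CM^2$, and all conjugates of their
coefficients have modulus at most $\exp(CM^b)$;
\item their values at $\xi$ have modulus at most $\exp(-cM^u)$;
\item they have no common zero within distance $\exp(-M^u)$ of $\xi$.
\end{enumerate}
Then $\trdeg_\Q\Q(\xi)>t$.
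\end{lemma}

\subsection{Coordinates of multiples of points}\label{sec:multiples}

Let $P_1,\ldots,P_n$ be points of an elliptic curve
$\cE\colon y^2w=x^3+a_4xw^2+a_6w^3$ over $\C$. Put $h=3n+2$, and let
$\xi\in\C^h$ consist of $a_4,a_6$ and homogeneous coordinates of the $P_j$.
Let $Y\subset\C^h$ be the set defined by the $n$ Weierstrass equations.
Every $\xi'\in Y$ near $\xi$ determines an elliptic curve $\cE'$ with points
$P'_1,\ldots,P'_n$. We write $\bm\cdot P'=\sum m_jP'_j$ and
$\mathbf X=(X_1,\ldots,X_h)$. The length of a polynomial is the sum of the
moduli of its coefficients.

\begin{lemma}\label{lem:multiples}
There is $C>0$ with the following property. For $M\geq1$ and
$\bm\in\{0,\ldots,M\}^n$, there is a triple $A_\bm\in\Z[\mathbf X]^3$, of
degree at most $CM^2$ and length at most $e^{CM^2}$, such that
$\|A_\bm(\xi)\|\geq e^{-CM^2}$. For every $\xi'\in Y$ near $\xi$, the vector
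$A_\bm(\xi')$ either vanishes or represents $\bm\cdot P'$.
\end{lemma}

\begin{proof}
Weierstrass curves have a finite complete system of addition laws of bidegree
$(2,2)$ with coefficients in $\Z[a_4,a_6]$~\cite{BL}. Each law returns either
zero or the sum of the two points, and at least one does not return zero.
By compactness of $\cE(\C)^2$, for vectors $U,V$ representing points of $\cE$,
some law returns a vector of norm at least $c\|U\|^2\|V\|^2$, with $c>0$ fixed.

Starting from $(0,1,0)$ and the coordinates of the $P_j$, use such laws to
define $A_\bm$ for $\bm\in\{0,1\}^n$. If the entries of $\bm$ are at most $2^i$,
write $\bm=\bm'+\bm''$ with entries at most $2^{i-1}$. Apply to
$A_{\bm'},A_{\bm''}$ the law which is largest at $\xi$. A common bound $B_i$
for the degree, the logarithm of the length and $-\log\|A_\bm(\xi)\|$ then
satisfies $B_i\leq4B_{i-1}+O(1)$. Thus $B_i=O(4^i)$.
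\end{proof}

\subsection{A zero estimate}

Put $\mu_j=y^jw^{d-j}$ for $0\leq j\leq d$. These forms are linearly
independent on every Weierstrass curve. We write
$\gamma^\bm=\prod\gamma_j^{m_j}$.

\begin{lemma}\label{lem:zero}
Let $n\geq2$, $d\geq4$, $M\geq18d+2$ and $J\leq M^n/4$. Let
$\gamma_1,\ldots,\gamma_n\in\C^\times$ be multiplicatively independent.
Suppose that $P'_1\in\cE'$ is not a torsion point of order at most $9d^2$.
Then no nonzero polynomial $\sum_{l=0}^J\sum_{j=0}^dc_{lj}z^l\mu_j$ vanishes
at all the points
\[
g_\bm=(\gamma^\bm,\bm\cdot P')\in\C^\times\times\cE',
\qquad\bm\in\{0,\ldots,dM\}^n.
\]
\end{lemma}

\begin{proof}
The zero set of such a polynomial has at most $J$ components of the form
$\{z_0\}\times\cE'$, and at most $3d$ others. Let $Z$ be the union of the
others, and put $g=(\gamma_1,P'_1)$.

We claim that $Z$ and $Z-eg$ have no common component for some $e$ with
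$1\leq e\leq9d^2+1$. Otherwise two values of $e$ match the same ordered pair of
components, so some component is stable under $e'g$ with $1\leq e'\leq9d^2$.
As $g$ has infinite order, this component is a coset of a connected algebraic
subgroup of dimension one. The only such subgroups are $\{1\}\times\cE'$ and
$\C^\times\times\{0\}$. The first is excluded by the definition of $Z$, and the
second would give $e'P'_1=0$. This proves the claim.

B\'ezout's theorem on $\mathbb P^1\times\cE'$ now gives
$|Z\cap(Z-eg)|\leq6dJ$. If the polynomial vanishes at all the $g_\bm$, then it
vanishes at both $g_\bm$ and $g_\bm+eg$ for at least $(dM)^n/2$ indices $\bm$.
The numbers $\gamma^\bm$ are distinct, so for all but $2J$ of these indices both
points lie on $Z$. Hence $(dM)^n/2\leq(6d+2)J\leq(6d+2)M^n/4$, which is false.
\end{proof}

\section{Images of algebraic numbers on an elliptic curve}\label{sec:rank}

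\begin{proposition}\label{prop:rank}
Let $k\subset\C$ be an algebraically closed field of finite transcendence
degree $t$, and let $\cE$ be an elliptic curve over $k$. Let
$P\colon\C^\times\to\cE(\C)$ be a nonconstant holomorphic homomorphism. Then
the group $\{\gamma\in\Qb^\times:P(\gamma)\in\cE(k)\}$ has rank at most $2t+1$.
\end{proposition}

Suppose that this group contains multiplicatively independent elements
$\gamma_1,\ldots,\gamma_n$, where $n=2t+2$. Put
$F=\Q(\gamma_1,\ldots,\gamma_n)$ and $P_j=P(\gamma_j)$, and choose
$\xi\in k^h$ as in Section~\ref{sec:multiples}. We shall verify the hypotheses
of Lemma~\ref{lem:criterion}.

The kernel of $P$ is discrete and cocompact, so it is
$\{z:z^\ell\in r_0^\Z\}$ for some $\ell\geq1$ and some nome $r_0$. It has rank
one, so we may assume that $P_1$ is not torsion. The map
\[
\Theta(z)=\theta(z^\ell;r_0)^3
\Bigl(\frac xw(P(z)),\ \frac yw(P(z)),\ 1\Bigr)
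\]
is a holomorphic lift of $P$ to $\C^3\setminus\{0\}$. The functional equation
of $\theta$ gives
\begin{equation}\label{eq:growth}
\bigl|\log\|\Theta(z)\|\bigr|\ll1+\log^2|z|.
\end{equation}

\subsection{The auxiliary polynomial}

Fix $d=2^{h+3}[F:\Q]$. For a large integer $M$, put
\[
N=M^n,\qquad J=\lfloor N/4\rfloor,\qquad
\Sigma_1=\{0,\ldots,M-1\}^n,\qquad\Sigma_2=\{0,\ldots,dM\}^n.
\]
Implied constants below are independent of $M$. For a family $p=(p_{lj})$ in
$\Z[\mathbf X]$, set
\[
Q_\bm[p]=\sum_{l=0}^J\sum_{j=0}^dp_{lj}\,\gamma^{l\bm}\mu_j(A_\bm)
\in F[\mathbf X].
\]
We choose $p\neq0$ such that
\begin{equation}\label{eq:siegel}
Q_\bm[p]=0\quad\text{in }F[\mathbf X]\qquad(\bm\in\Sigma_1).
\end{equation}
Let $\delta=O(M^2)$ be an integer bounding the degrees of the $\mu_j(A_\bm)$,
and allow each $p_{lj}$ degree $\delta$ in each variable. There are at least
$dN(\delta+1)^h/4$ unknown integers. There are at most
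$2^h[F:\Q]N(\delta+1)^h$ equations over $\Z$, which is at most half as many.
Their coefficients have size $e^{O(NM)}$. Siegel's lemma gives a solution with
coefficients of size $e^{O(NM)}$.

Let $B$ be the ball of radius $e^{-N^2}$ about $\xi$, and let $\xi'\in B\cap Y$.
The family $p$ may vanish at $\xi'$. As in~\cite{Dia}, choose a multi-index $I$
of least order for which the divided partial derivative
$p^{(I)}=\frac1{I!}\,\partial^{|I|}p/\partial\mathbf X^I$ does not vanish at
$\xi'$. For $\bm\in\Sigma_2$, the polynomial $Q_\bm[p^{(I)}]$ has degree
$O(M^2)$. Its coefficients have a common denominator and conjugates of size
$e^{O(NM)}$.

Leibniz's rule applied to \eqref{eq:siegel} shows that $Q_\bm[p^{(I)}]$
vanishes at $\xi'$ for $\bm\in\Sigma_1$. Therefore
\begin{equation}\label{eq:small1}
\bigl|Q_\bm[p^{(I)}](\xi)\bigr|\leq e^{-N^2+O(NM)}\qquad(\bm\in\Sigma_1).
\end{equation}

\subsection{Estimate at the remaining points}

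Consider the holomorphic functions on $\C^\times$
\[
\Phi(z)=\sum_{l,j}p^{(I)}_{lj}(\xi)\,z^l\mu_j(\Theta(z)),\qquad
\Pi(z)=z^{-\lfloor N/2\rfloor}\prod_{\bm\in\Sigma_1}(z-\gamma^\bm).
\]
For $\bm\in\Sigma_2$, the vectors $A_\bm(\xi)$ and $\Theta(\gamma^\bm)$ are
proportional. By Lemma~\ref{lem:multiples} and \eqref{eq:growth}, the numbers
$Q_\bm[p^{(I)}](\xi)$ and $\Phi(\gamma^\bm)$ therefore differ by a factor of
modulus $e^{O(M^2)}$. By Liouville's inequality, the numbers $\gamma^\bm$ with
$\bm\in\Sigma_2$, and their nonzero differences, have modulus $e^{O(M)}$.
These last two estimates are two-sided.

Fix $0<\varepsilon<1$. Since $n\geq2$, all these points lie well inside the
annulus bounded by $|z|=e^{\pm\varepsilon N}$. On both circles,
\[
\log|\Pi|\geq\tfrac12\varepsilon N^2-O(NM),\qquad
\log|\Phi|\leq\tfrac14\varepsilon N^2+C_0\varepsilon^2N^2+O(NM),
\]
where $C_0$ is independent of $\varepsilon$ and $M$. Choose $\varepsilon$ with
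$C_0\varepsilon\leq1/8$. For $z_0=\gamma^{\bm'}$ with
$\bm'\in\Sigma_2\setminus\Sigma_1$, integration over the boundary of the annulus
gives
\[
\frac{\Phi(z_0)}{\Pi(z_0)}
=\frac1{2\pi\sqrt{-1}}\oint\frac{\Phi(z)\,dz}{\Pi(z)(z-z_0)}
+\sum_{\bm\in\Sigma_1}\frac{\Phi(\gamma^\bm)}{\Pi'(\gamma^\bm)(z_0-\gamma^\bm)}.
\]
Both $|\Pi(z_0)|$ and $|\Pi'(\gamma^\bm)|^{-1}$ are at most $e^{O(NM)}$.
With \eqref{eq:small1}, we obtain
\begin{equation}\label{eq:small2}
\bigl|Q_\bm[p^{(I)}](\xi)\bigr|\leq e^{-\varepsilon N^2/8+O(NM)}
\qquad(\bm\in\Sigma_2).
\end{equation}

\subsection{The transcendence degree}

Take the equations of $Y$, together with the polynomials $Q_\bm[p^{(I)}]$
cleared of denominators. Here $\bm\in\Sigma_2$, and $I$ runs over the finitely
many multi-indices arising from points of $B\cap Y$.

This set has no common zero $\xi'\in B$. Such a zero would lie on $Y$.
For large $M$, Lemma~\ref{lem:multiples} gives $A_\bm(\xi')\neq0$ for all
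$\bm\in\Sigma_2$, and by continuity $P'_1$ is not torsion of order at most
$9d^2$. For the index $I$ attached to $\xi'$, the coefficients
$c_{lj}=p^{(I)}_{lj}(\xi')$ would then contradict Lemma~\ref{lem:zero}.

By \eqref{eq:small2}, Lemma~\ref{lem:criterion} applies with $b=n+1$ and
$u=2n=b+2t+1$. It gives $\trdeg_\Q\Q(\xi)>t$, although $\xi\in k^h$.
This proves Proposition~\ref{prop:rank}.

\section{Generic points on an algebraic group}\label{sec:generic}

\subsection{Definitions and assumptions}\label{sec:groups}

For a nome $r$, let $\wp(z)$ be the Weierstrass function of the lattice
$2\pi\sqrt{-1}\,\Z+\Z\log r$, evaluated at $\log z$. It differs from
$-\partial\zeta$ by a constant. The pair $(\wp,\partial\wp)$ identifies
$\C^\times/r^\Z$ with a curve $\cE\colon y^2=4x^3-g_2x-g_3$.
Put $h_c(z)=\theta(cz)/\theta(z)$. Then
\[
\zeta(rz)=\zeta(z)-1,\qquad h_c(rz)=c^{-1}h_c(z).
\]

Let $C\subset\C^\times$ be a finite set whose elements, together with $r$, are
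multiplicatively independent. The group
\[
G(r,C)=\bigl(\C^\times\times\C\times(\C^\times)^C\bigr)\big/
\bigl\langle(r,1,(c)_{c\in C})\bigr\rangle
\]
is an extension of $\cE$ by $\mathbb G_a\times\mathbb G_m^C$. At the class of
$(z,u,(v_c))$ we have the well-defined meromorphic functions
\begin{equation}\label{eq:coordinates}
\wp(z),\qquad\partial\wp(z),\qquad u+\zeta(z),\qquad v_ch_c(z)\quad(c\in C).
\end{equation}
Replacing $\zeta$ and $h_c$ by translates gives local trivializations over
$\cE$ whose transition functions are elliptic. In the coordinates
\eqref{eq:coordinates}, the group law is given by the factor systems
\[
\zeta(zz')-\zeta(z)-\zeta(z')
=\frac12\,\frac{\partial\wp(z)-\partial\wp(z')}{\wp(z)-\wp(z')}-\frac12,
\qquad\frac{h_c(zz')}{h_c(z)h_c(z')},
\]
which are rational on $\cE\times\cE$. Thus $G(r,C)$ is an algebraic group with
birational coordinates \eqref{eq:coordinates}; see~\cite[Chapter~VII]{Ser}.

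By a \emph{field of definition} we mean an algebraically closed field
$k\subset\C$ of finite transcendence degree over which $\cE$ and these factor
systems are defined. The group and its coordinates are then defined over $k$.
The divisor of the factor system attached to $c$ is defined over the algebraic
closure of $\Q(g_2,g_3,\wp(c))$, and it determines that factor system up to a
constant. Hence adding an element to $C$ requires raising the transcendence
degree of $k$ by at most two.

Now fix pairwise multiplicatively independent algebraic nomes $r_1,\ldots,r_s$
and corresponding sets $C_1,\ldots,C_s$. Objects attached to $r_i$ carry the
index $i$. Put
\[
G=\prod_{i=1}^sG(r_i,C_i),\qquad g=\dim G,
\]
and let $\varphi\colon\C^\times\to G(\C)$ be the homomorphism with components
$z\mapsto(z,0,(1))$. We call $\varphi(\gamma)$ \emph{generic over $k$} if
$\trdeg_kk(\varphi(\gamma))=g$. In that case the $g$ numbers
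\begin{equation}\label{eq:groupvalues}
\wp_i(\gamma),\qquad\zeta_i(\gamma),\qquad
\theta_i(c\gamma)/\theta_i(\gamma)\qquad(1\leq i\leq s,\ c\in C_i)
\end{equation}
are defined and form a transcendence basis of $k(\varphi(\gamma))$ over $k$.

\begin{proposition}\label{prop:generic}
Let $k$ be a field of definition of $G$, of transcendence degree $t$. The set of
$\gamma\in\Qb^\times$ for which $\varphi(\gamma)$ is not generic over $k$ is
$(g,\,2(t+g^2)+1)$-sparse.
\end{proposition}

The rest of this section proves Proposition~\ref{prop:generic}.

\subsection{Quotients of the group}

\begin{lemma}\label{lem:quotients}
\begin{enumerate}
\item Every algebraic homomorphism from $G$ to $\mathbb G_a$ or $\mathbb G_m$ is
trivial.
\item If $\chi$ is an algebraic homomorphism from $G$ onto an elliptic curve,
then $\chi\circ\varphi$ is not constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat one factor $G(r,C)$. A homomorphism to $\mathbb G_a$
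lifts to $(z,u,v)\mapsto\alpha u$. An algebraic homomorphism to $\mathbb G_m$ is
trivial on $\mathbb G_a$, so it lifts to $z^n\prod v_c^{n_c}$. Evaluation at
$(r,1,(c))$ gives $\alpha=0$ in the first case. In the second it gives
$r^n\prod c^{n_c}=1$, so all the exponents vanish.

(2) Write $r_i=\exp(2\pi\sqrt{-1}\,\tau_i)$ and $V_i=\Q+\Q\tau_i$. The spaces
$V_i$ are distinct, by the assumption on the nomes. The map $\chi$ factors
through $\prod\cE_i=\prod\C/(\Z+\Z\tau_i)$. It is therefore induced by a nonzero
linear form $\sum\lambda_iz_i$, with values in some $\C/\Lambda$.
Put $V=\Q\Lambda$. If $\lambda_i\neq0$, then $V_i=\lambda_i^{-1}V$ and
$\lambda_i\in V$. In particular, no two nonzero $\lambda_i$ have a rational ratio.

Suppose that $\chi\circ\varphi$ is constant, that is, $\sum\lambda_i=0$.
Then at least three coefficients are nonzero, say
$\lambda_1,\lambda_2,\lambda_3$. Since $\lambda_i/\lambda_j\in V_j$, the six
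numbers
\[
\exp(2\pi\sqrt{-1}\,\lambda_i/\lambda_j)\qquad(i=1,2,\quad j=1,2,3)
\]
are algebraic. By the six exponentials theorem~\cite[Chapter~II]{Lan}, the
three numbers $1/\lambda_j$ are linearly dependent over $\Q$. Thus
\[
\lambda_3=a\lambda_1+b\lambda_2,\qquad
1/\lambda_3=a'/\lambda_1+b'/\lambda_2,\qquad a,b,a',b'\in\Q^\times.
\]
With $\rho=\lambda_1/\lambda_2$, multiplication gives
$1=aa'+bb'+ab'\rho+a'b\rho^{-1}$. Hence
$V_2=\Q+\Q\rho=\Q+\Q\rho^{-1}=V_1$, a contradiction.
\end{proof}

\subsection{Existence of one generic point}

Let $W$ be the $k$-space of invariant $1$-forms on $G$, and let
$\Omega_{\C/k}$ be the space of K\"ahler differentials. Regard
$\varphi(\gamma)$ as a $k$-morphism $\operatorname{Spec}\C\to G$. Pullback
defines a $\C$-linear map
\[
\delta_\gamma\colon W\otimes_k\C\longrightarrow\Omega_{\C/k}.
\]
Invariant forms are additive under the group law, and they span every cotangent
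space. Thus the image of $\delta_\gamma$ is spanned by the differentials of the
elements of $k(\varphi(\gamma))$, and
\begin{equation}\label{eq:additive}
\delta_{\gamma\gamma'}=\delta_\gamma+\delta_{\gamma'},\qquad
\operatorname{rank}\delta_\gamma=\trdeg_kk(\varphi(\gamma)).
\end{equation}

\begin{lemma}\label{lem:one}
Every subgroup $\Gamma\subset\Qb^\times$ of rank at least $2(t+g)$ contains an
element $\gamma$ for which $\varphi(\gamma)$ is generic over $k$.
\end{lemma}

\begin{proof}
Choose $\gamma_0\in\Gamma$ for which the rank $\rho$ of $\delta_{\gamma_0}$ is
maximal, and suppose that $\rho<g$. Let $k'$ be the algebraic closure of
$k(\varphi(\gamma_0))$ in $\C$. The map $\delta_{\gamma_0}$ sends $W\otimes k'$
into the $\rho$-dimensional $k'$-space $\Omega_{k'/k}$. It therefore kills some
nonzero $\omega\in W\otimes k'$.

We claim that $\delta_\gamma\omega\in\operatorname{im}\delta_{\gamma_0}$ for every
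$\gamma\in\Gamma$. Choose $\omega_1,\ldots,\omega_\rho$ with independent images
under $\delta_{\gamma_0}$. If the claim fails, then for a large integer $N$ the
vectors
\[
(\delta_{\gamma_0}+N^{-1}\delta_\gamma)\omega_i\quad(1\leq i\leq\rho),
\qquad\delta_\gamma\omega
\]
are independent. They all lie in the image of $\delta_{\gamma_0^N\gamma}$,
contrary to the choice of $\gamma_0$.

The image of $\delta_{\gamma_0}$ maps to zero in $\Omega_{\C/k'}$. Hence $\omega$,
viewed as a form on $G$ over $k'$, has zero pullback under $\varphi(\gamma)$ for
all $\gamma\in\Gamma$. Let $Z_\gamma$ be the Zariski closure of $\varphi(\gamma)$
over $k'$. It is irreducible. In characteristic zero the map
$\Omega_{k'(Z_\gamma)/k'}\to\Omega_{\C/k'}$ is injective, so $\omega$ restricts to
zero on the smooth locus of $Z_\gamma$.

Choose $z_\gamma\in Z_\gamma(k')$, and let $H$ be the subgroup generated by all
the $Z_\gamma-z_\gamma$. These varieties are irreducible and contain $0$. Hence
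$H$ is a connected algebraic subgroup over $k'$, and it is a finite sum of
varieties $\pm(Z_\gamma-z_\gamma)$. The pullback of $\omega$ under this sum map is
zero, by invariance. The map is dominant, so $\omega|_H=0$ and $H\neq G$.
By construction, the image of each $\varphi(\gamma)$ in $G/H$ is defined over $k'$.

By Lemma~\ref{lem:quotients}(1), the group $G/H$ is not linear. By Chevalley's
theorem it has a nonzero abelian quotient. This is a quotient of $\prod\cE_i$,
so it maps onto an elliptic curve over $k'$. Let $\chi$ be the resulting map
from $G$. By Lemma~\ref{lem:quotients}(2), Proposition~\ref{prop:rank} applies to
$\chi\circ\varphi$ and $k'$. It gives
$\operatorname{rank}\Gamma\leq2(t+\rho)+1<2(t+g)$, a contradiction.
\end{proof}

\subsection{The exceptional set}

Let $a\in\Qb^\times$, and let each of $A_1,\ldots,A_g$ consist of $2(t+g^2)+1$
multiplicatively independent algebraic numbers. Fix a basis
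$\omega_1,\ldots,\omega_g$ of $W$. In $\bigwedge^g\Omega_{\C/k}$, put
\[
w(\gamma)=\delta_\gamma\omega_1\wedge\cdots\wedge\delta_\gamma\omega_g,\qquad
B(\gamma_1,\ldots,\gamma_g)=\sum_{\sigma\in\mathfrak S_g}
\delta_{\gamma_{\sigma(1)}}\omega_1\wedge\cdots\wedge
\delta_{\gamma_{\sigma(g)}}\omega_g.
\]
By \eqref{eq:additive}, it suffices to find $\gamma\in aA_1\cdots A_g$ with
$w(\gamma)\neq0$.

The ratios of elements of $A_j$ generate a group $\Gamma_j$ of rank $2(t+g^2)$.
Apply Lemma~\ref{lem:one} successively to choose $\gamma_j\in\Gamma_j$ with
$\varphi(\gamma_j)$ generic over the algebraic closure of
$k(\varphi(\gamma_1),\ldots,\varphi(\gamma_{j-1}))$. The $g^2$ vectors
$\delta_{\gamma_j}\omega_i$ are then linearly independent. Hence
$B(\gamma_1,\ldots,\gamma_g)\neq0$.

The map $B$ is a homomorphism in each variable. Therefore
$B(a_1/a'_1,\ldots,a_g/a'_g)\neq0$ for some $a_j,a'_j\in A_j$.
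Expanding by \eqref{eq:additive}, we have
\[
B(a_1/a'_1,\ldots,a_g/a'_g)
=\sum_{I\subset\{1,\ldots,g\}}(-1)^{g-|I|}\,
w\Bigl(a\prod_{j\in I}a_j\prod_{j\notin I}a'_j\Bigr).
\]
One term on the right is nonzero. This proves Proposition~\ref{prop:generic}.

\section{Jacobi theta functions}\label{sec:theta}

\subsection{From quotients to theta values}

The function $\theta_i$ is not itself a coordinate on $G$. We reach it by
comparing several translates.

\begin{proposition}\label{prop:theta}
Keep the notation of Proposition~\ref{prop:generic}. For all
$\gamma\in\Qb^\times$ outside a sparse set, the numbers \eqref{eq:groupvalues}
and $\theta_1(\gamma),\ldots,\theta_s(\gamma)$ are defined and algebraically
independent over $k$. The parameters of the sparse set depend only on $s,g,t$.
\end{proposition}

\begin{proof}
Put $g'=g+s(s+1)$. Suppose that the exceptional set contains
$aA_0A_1\cdots A_{g'}$, where the common size $R$ of the $A_j$ is large in terms
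of $s,g,t$. The $r_i$ and the elements of the $C_i$ generate a group of rank at
most $g$. Choose $c_0,\ldots,c_s\in A_0$ multiplicatively independent modulo this
group, and add them to every $C_i$. We obtain a pair $(G',\varphi')$ with
$\dim G'=g'$.

Let $k'\supset k$ be a field of definition of $G'$ over which the points
$\varphi(c_0),\ldots,\varphi(c_s)$ of $G$ are defined. We can take its
transcendence degree to be at most $t+(2s+g)(s+1)$. By
Proposition~\ref{prop:generic}, there is $\gamma\in aA_1\cdots A_{g'}$ with
$\varphi'(\gamma)$ generic over $k'$. Then $\varphi(\gamma)$ is generic over $k'$,
and the $s(s+1)$ numbers
\[
\theta_i(c_e\gamma)/\theta_i(\gamma)\qquad(1\leq i\leq s,\ 0\leq e\leq s)
\]
are algebraically independent over $k''=k'(\varphi(\gamma))$.

Each point $\varphi(c_e\gamma)=\varphi(c_e)+\varphi(\gamma)$ is defined over $k''$.
It is generic over $k'$, and hence over $k$. Since $c_e\gamma$ is exceptional,
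the numbers $\theta_1(c_e\gamma),\ldots,\theta_s(c_e\gamma)$ must be algebraically
dependent over $k''$. Thus all the $\theta_i(\gamma)$ and $\theta_i(c_e\gamma)$
together generate an extension of $k''$ of transcendence degree at most
\[
s+(s+1)(s-1)<s(s+1).
\]
This is a contradiction.
\end{proof}

To prove Corollary~\ref{cor:explicit}, take every $C_i$ empty, and let $k$ contain
$K$ and the constants $\wp_i+\partial\zeta_i$. The values of
$\theta_i,\zeta_i,\wp_i$ at $-\gamma$ generate the same field over $k$ as those of
$\theta_i,\partial\theta_i,\partial^2\theta_i$, which are the numbers in the
corollary.

\subsection{Algebraic independence}

We prove Theorem~\ref{thm:main}. Only finitely many nomes and shifts $c$ occur in
$f_1,\ldots,f_m$. Multiplicatively dependent nomes have a common power, and
$\theta(z;r)$ is a constant multiple of $\prod_{j=0}^{a-1}\theta(r^jz;r^a)$.
We may therefore assume that the nomes $r_1,\ldots,r_s$ are pairwise
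multiplicatively independent.

Among the shifts occurring with $r_i$, choose a maximal set $C_i$ as in
Section~\ref{sec:groups}. Any other shift $c'$ satisfies
$c'^{\,a}=r_i^b\prod_{c\in C_i}c^{a_c}$ with integer exponents and $a\neq0$. Then
$z^bh_{i,c'}^a\prod_ch_{i,c}^{-a_c}$ is invariant under $z\mapsto r_iz$, so it lies
in $\C(\wp_i,\partial\wp_i)$. The same is true of $\zeta_i(cz)-\zeta_i(z)$ and of
the derivatives of $\zeta_i(cz)$, for every $c$.
Let $u=(u_1,\ldots,u_N)$ list the $N=g+s$ functions of
Proposition~\ref{prop:theta}. It follows that every $f_j$ is algebraic over
$\C(z,u)$.

Extend $f_1,\ldots,f_m$ to a transcendence basis $f=(f_1,\ldots,f_{N'})$ of
$\C(z,u,f_1,\ldots,f_m)$ over $\C(z)$. Then $N'\leq N$. Each $u_j$ satisfies a
polynomial equation over $\C[z,f]$, with leading coefficient $\rho_j\neq0$.
Each of the functions $f_j$ and $\rho_j$ in turn satisfies a polynomial equation
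over $\C[z,u]$ whose leading and constant coefficients are nonzero.
Represent all coefficients by polynomials. Let $k\supset K$ be a field of
definition of $G$ containing the finitely many complex numbers which occur in
them. Its transcendence degree can be bounded in terms of $f_1,\ldots,f_m$ and
$\trdeg_\Q K$.

Outside a finite set of $\gamma$, independent of $K$, these leading and constant
coefficients remain nonzero polynomials in $u$ when $z=\gamma$. Suppose that
$\gamma$ also lies outside the sparse set of Proposition~\ref{prop:theta}.
Then these polynomials do not vanish at $u(\gamma)$. Hence the $f_j$ and $\rho_j$
have neither zeros nor poles at $\gamma$. Every $u_j(\gamma)$ is therefore
algebraic over $k(f(\gamma))$, and
\[
\trdeg_kk\bigl(f_1(\gamma),\ldots,f_{N'}(\gamma)\bigr)\geq N\geq N'.
\]
The union of a sparse set and a finite set is sparse, so
Theorem~\ref{thm:main} follows.

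\subsection{The series \texorpdfstring{$T$, $E$ and $L$}{T, E and L}}

Apply Corollary~\ref{cor:explicit} with $s=1$ and $K=\Q((r;r)_\infty)$.
Outside a sparse set, $\theta(-\gamma)$ and $\zeta(-\gamma)$ are transcendental over
$K$. By \eqref{eq:reflection}, $f(\gamma)$ and $f(1/\gamma)$ cannot then both be
algebraic, for $f=T,E,L$. If $r$ is real and $|\gamma|=1$, these two numbers are
complex conjugates, so both are transcendental. The assertions about density
follow from Lemma~\ref{lem:count}, since inversion preserves heights.
This proves Theorem~\ref{thm:series}.

\begin{remark}
The case $\alpha=q$ of the family in~\cite{KY} is the generalized $q$-logarithm
$\ell_q(z,v)=z\sum_{n\geq1}v^n/(q^n-z)$. Let $r$ and $v\neq1$ be algebraic, with
$|r|<|v|<|q|$. Kronecker's identity reads
\[
\frac{(r;r)_\infty^3\,\theta(vz)}{\theta(v)\theta(z)}
=\frac{1-vz}{(1-v)(1-z)}+\ell_q(z,v)-\ell_q(1/z,1/v).
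\]
The left side lies in $\mathcal F$ and has infinitely many poles, so
Theorem~\ref{thm:main} applies to it. Outside a sparse set, one of
$\ell_q(\gamma,v)$ and $\ell_q(1/\gamma,1/v)$ is transcendental. Both are if,
in addition, $q$ is real and $|\gamma|=|v|=1$.
\end{remark}

\section{Finitely generated groups}\label{sec:finite}

We prove Theorem~\ref{thm:finite} by showing that algebraic values give integral
points on an elliptic curve over a function field. We use two known results.
First, the invariant $j(\cE)$ of $\cE=\C^\times/r^\Z$ is transcendental for
algebraic $r$~\cite{BDGP}. Second, let $F$ be a function field in one variable
over an algebraically closed field of characteristic zero. An elliptic curve over
$F$ with nonconstant $j$-invariant has only finitely many $F$-points whose
$x$-coordinate is integral outside a given finite set of places
\cite[Chapter~III, \S12]{Sil}.

\subsection{The addition formula}

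Put $\Theta=(\Theta_1,\Theta_2,\Theta_3)=\theta^3\cdot(\wp,\partial\wp,1)$.
This vector is holomorphic and nowhere zero, and $\Theta(rz)=-z^{-3}\Theta(z)$.
The holomorphic solutions of $f(rz)=z^{-6}f(z)$ form a space of dimension six,
spanned by the quadratic monomials in $\Theta$. The function
$w^3\Theta_a(zw)\Theta_b(z/w)$ belongs to this space in each variable. Hence
\begin{equation}\label{eq:addition}
w^3\Theta_a(zw)\Theta_b(z/w)=W_{ab}\bigl(\Theta(z),\Theta(w)\bigr)
\qquad(1\leq a,b\leq3)
\end{equation}
for forms $W_{ab}$ of bidegree $(2,2)$ without common zero on $\cE\times\cE$.
Differentiation gives
\begin{equation}\label{eq:derived}
2w^3(\partial\Theta_a)(zw)\,\Theta_b(z/w)
=(\partial_z+\partial_w-3)\,W_{ab}\bigl(\Theta(z),\Theta(w)\bigr).
\end{equation}

\subsection{Valuations of theta values}

Let $\gamma_1,\ldots,\gamma_n$ generate $\Gamma$. Choose a finitely generated field
containing $\kappa,g_2,g_3$, the coefficients of the $W_{ab}$, and the coordinates of
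\[
\Theta(\gamma_i),\qquad\Theta(\gamma_i\gamma_j),\qquad
(\partial\Theta)(\gamma_i^{\pm1}).
\]
Extend $j(\cE)$ to a transcendence basis of this field. Let $k$ be the algebraic
closure of the field generated by the other basis elements, and let $F$ be the
compositum. Then $F/k$ is a function field in one variable, $j(\cE)\notin k$, and
$\Gamma$ maps into $\cE(F)$.

Extend each place $v$ of $F/k$ to a real valuation on $\C$. It is trivial on
$\Qb$. For a vector, let $v$ denote the minimum over its coordinates.
By the Nullstellensatz, a power of each product $U_aV_b$ lies in the ideal of
$F[U,V]$ generated by the $W_{ab}$ and the two cubic equations. Consequently, for
all $v$ outside a finite set $\Sigma$,
\[
\min_{a,b}v\bigl(W_{ab}(U,V)\bigr)=2v(U)+2v(V)
\]
whenever $U,V$ represent points of $\cE$. Enlarge $\Sigma$ so that all the nonzero
numbers listed above are units outside it, and let $v\notin\Sigma$.

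By \eqref{eq:addition}, the function $\gamma\mapsto v(\Theta(\gamma))$ satisfies the
parallelogram law on $\Gamma$. It is therefore a quadratic form, and it vanishes at
all $\gamma_i$ and $\gamma_i\gamma_j$. Hence it is zero. Equation
\eqref{eq:derived} then shows that the condition
$v((\partial\Theta)(\gamma))\geq0$ is preserved under products. Thus
\begin{equation}\label{eq:integral}
v(\Theta(\gamma))=0,\qquad v\bigl((\partial\Theta)(\gamma)\bigr)\geq0
\qquad(\gamma\in\Gamma).
\end{equation}

\subsection{Transcendence}

Let $\gamma\in\Gamma\setminus r^\Z$, and suppose that $v(\wp(\gamma))=-2e<0$ for some
$v\notin\Sigma$. The Weierstrass equation gives $v(\partial\wp(\gamma))=-3e$.
By \eqref{eq:integral}, $v(\kappa\theta(\gamma))=e>0$, so $\kappa\theta(\gamma)$ is
transcendental. Moreover,
\[
\partial\Theta_2=\theta^3\bigl(3\zeta\,\partial\wp+6\wp^2-g_2/2\bigr).
\]
If $\zeta(\gamma)$ were algebraic, the right side would have valuation
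$3e-4e<0$ at $\gamma$, contrary to \eqref{eq:integral}.

Therefore, if $\kappa\theta(\gamma)$ or $\zeta(\gamma)$ is algebraic, the image of
$\gamma$ in $\cE(F)$ is integral outside $\Sigma$. There are finitely many such
points, which proves the first assertion of Theorem~\ref{thm:finite}.

For the second, take $\Gamma=\langle-1,\gamma\rangle$, with $\kappa=1$ and with
$\kappa=1/(r;r)_\infty$. The numbers $-\gamma^n$ are distinct modulo $r^\Z$.
The assertion now follows from \eqref{eq:reflection} and complex conjugation.

\end{document}
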